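\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\bigO{{\cal O}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Pinf}{P^{(\infty)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Uniform asymptotics across the trailing edge for the Korteweg-de Vries equation in the small dispersion limit}
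\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain one asymptotic formula for the solution of $u_t+6uu_x+\e^2u_{xxx}=0$ which holds, as $\e\to0$, on a fixed interval containing the trailing edge of the oscillatory zone. It is a sum of about $1/\e$ solitons on a slowly varying background, and its remainder is of exact order $\e$. It connects the soliton expansion of Claeys and Grava to the modulated elliptic wave. The initial data have one negative hump and are smooth, but need not be analytic, and the result holds at almost every time after the gradient catastrophe. The proof is a Riemann-Hilbert analysis with a Hermite parametrix of arbitrary degree.
\end{abstract}

\section{Introduction}

This paper concerns the limit $\e\to0$ in the Cauchy problem for the Korteweg-de Vries (KdV) equation
\begin{equation}\label{KdV}
u_t+6uu_x+\e^2u_{xxx}=0,\qquad u(x,0,\e)=u_0(x),
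\end{equation}
for initial data with one negative hump. Before the time $t_c=1/\max(-6u_0')$, the solution is close to that of the Hopf equation $u_t+6uu_x=0$. Later on, oscillations of wavelength $\bigO(\e)$ fill an interval $[x^-(t),x^+(t)]$. In its interior they are described by an elliptic wave whose branch points $\beta_1>\beta_2>\beta_3$ obey the Whitham equations \cite{GP,LL,V,DVZ}. This description degenerates at the point of gradient catastrophe, at the leading edge $x^-$, where $\beta_2=\beta_3$, and at the trailing edge $x^+$, where $\beta_1=\beta_2=v^+$ and $\beta_3=u^+$. Claeys and Grava analyzed these three regimes in \cite{CG1,CG2,CG3}. Their result for the trailing edge can be written as
\begin{align}
&u(x,t,\e)=u^++2(v^+-u^+)\sum_{n\ge0}\sech^2\widehat X_n+\bigO(\e\ln^2\e),\label{CG}\\
&\widehat X_n=\sqrt{v^+-u^+}\,\frac{x-x^+}{\e}+\left(n+\tfrac12\right)\ln(\sqrt2\,\gamma^+)-\frac12\ln\frac{n!\,\e^{n+1/2}}{\sqrt{2\pi}},\nonumber
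\end{align}
with an explicit constant $\gamma^+$. It is proved for analytic data with a generic gradient catastrophe, for $t$ close to $t_c$, and for $x-x^+=\bigO(\e\ln\e)$.

Formula (\ref{CG}) thus covers a bounded number of pulses, and it is not the limit of the elliptic wave. Grava and Klein \cite{GK} compared the two approximations numerically. They asked for connection formulas, and they stated the expectation that the error of the elliptic approximation is $\bigO(\e)$. To our knowledge, (\ref{CG}) has not been extended since. The closest results concern other problems. For the long time behavior of the modified KdV equation with step-like data, Bertola and Minakov \cite{BM} covered the corresponding transition by several expansions, with errors that deteriorate at intermediate scales. For random matrices, a growing number of eigenvalues in a new band was studied in \cite{BLM}, and a uniform transition from one gap to two gaps in \cite{FK}. An analogue of (\ref{CG}) for the Benjamin-Ono equation is described in \cite{GGM}.

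Our purpose is to describe the entire transition by one formula with error $\bigO(\e)$, without analyticity, genericity, or smallness of $t-t_c$.

\begin{Assumptions}\label{ass}\
\begin{itemize}
\item[(a)] $u_0\in H^k(\mathbb R)$ for every $k$, and $x^2u_0\in L^2(\mathbb R)$.
\item[(b)] $u_0(0)=-1$, $u_0'<0$ on $(-\infty,0)$, and $u_0'>0$ on $(0,\infty)$.
\end{itemize}
\end{Assumptions}

Up to a translation, the data of \cite{CG3} are of this type. Let $f_L$ and $f_R$ be the inverses of the decreasing and increasing parts of $u_0$, and let $F=-f_L'$. The catastrophe is called \emph{generic} if $F$ attains its minimum $6t_c$ at a single point $u_c$ and $F''(u_c)>0$.

\medskip

We need the modulation equations in integrated form. For $\xi\in\mathbb R$ put $\beta_3=u_0(\xi)$ and
\begin{equation}\label{W}
W(\lb)=\int_{f_L(\lb)}^{\xi}\sqrt{\lb-u_0(y)}\,dy,\qquad \Theta(\lb)=\frac{W'(\lb)}{\sqrt{\lb-\beta_3}}>0,\qquad \beta_3<\lb<0.
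\end{equation}
If $\xi<0$, then $\Theta(\lb)=\int_0^1F(\lb+(\beta_3-\lb)\sigma^2)\,d\sigma$, and this extends $\Theta$ smoothly to $(-1,0)$. Let $\beta_3<\beta_2\le\beta_1<0$. We call $[\beta_2,\beta_1]=[v-\rho,v+\rho]$ the \emph{band}, and we write $\langle f(\eta)\rangle=\frac1\pi\int_0^\pi f(v+\rho\cos\vartheta)\,d\vartheta$. Fractional powers are principal, and on the real line we take their boundary values from above. Set
\begin{align}
&w(\lb)=\prod_{j=1}^3(\lb-\beta_j)^{1/2},&&h(\lb)=\left\langle\frac{\Theta(\lb)-\Theta(\eta)}{\lb-\eta}\right\rangle,\label{wh}\\
&\varphi(\lb)=W(\beta_3)+\Re\int_{\beta_3}^\lb wh,&&\ell=\varphi(\beta_2),\qquad \nu=\frac1\pi\int_{\beta_2}^{\beta_1}|w|\,h.\label{ellnu}
\end{align}
The modulation equations for $(\xi,\beta_1,\beta_2)$ are
\begin{equation}\label{mod}
6t=\langle\Theta(\eta)\rangle,\qquad x=\xi+6t\beta_3-2\langle(\eta-v)\Theta(\eta)\rangle,
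\end{equation}
together with $\ell=0$. These are the endpoint conditions for the $G$-function of \cite{DVZ}. They give the hodograph solution of the Whitham equations \cite{Tian,GT,GK}, but we will not use this. We call a solution \emph{regular} if
\begin{itemize}
\item[(R1)] $h>0$ on the band and $\varphi>0$ on $(\beta_3,0)\setminus[\beta_2,\beta_1]$,
\item[(R2)] either $\xi>0$, or $\xi<0$ and $h<0$ on $(-1,\beta_3]$.
\end{itemize}

For $t>t_c$, let $\xi^+$ be the supremum of those $\xi$ for which $W(\lb)<4t(\lb-\beta_3)^{3/2}$ for some $\lb\in(\beta_3,0)$. The trailing edge is $x^+=\xi^++6tu^+$, where $u^+=u_0(\xi^+)$. We call $t$ a \emph{regular time} if, for some $v^+$, the triple $(\xi^+,v^+,v^+)$ is a regular solution at $x=x^+$. When $\xi^+<0$, the equations for this triple are those of \cite{CG3}, with $\theta=-\Theta$. By Lemma \ref{lem family} below, the triple continues to a family of regular solutions for $x$ in a maximal interval $(x_*,x^+]$, with $x_*<x^+$. Along this family $\nu=\nu(x)$ is strictly decreasing.

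\begin{proposition}\label{prop reg}
Under Assumptions \ref{ass}, almost every $t>t_c$ is a regular time. If the catastrophe is generic, there is $T>t_c$ such that every $t\in(t_c,T)$ is regular and $\beta_2-\beta_3\to0$ as $x\downarrow x_*$. In that case $x_*$ is the leading edge $x^-$.
\end{proposition}

Let $K,E$ and $K',E'$ be the complete elliptic integrals for the modulus $s$, where $s^2=(\beta_2-\beta_3)/(\beta_1-\beta_3)$, and for its complement. Define
\begin{equation}\label{aB}
a=\frac{\pi\sqrt{\beta_1-\beta_3}}{2K'},\qquad B=\beta_1+\beta_2-\beta_3-2(\beta_1-\beta_3)\frac{E'}{K'},\qquad \Lambda=\frac{\pi K}{K'}.
\end{equation}
These are functions of $x\in(x_*,x^+]$. For $x>x^+$ we put $\nu(x)=0$, and we let $B(x)$ be the branch of the Hopf solution through $(x^+,u^+)$. For $n=0,1,\dots$ define $x_n$, $a_n$ and $d_n$ by
\begin{equation}\label{xn}
\nu(x_n)=\left(n+\tfrac12\right)\e,\qquad a_n=a(x_n),\qquad d_n=\ln\frac{n!\,e^{n+1/2}}{\sqrt{2\pi}\,(n+\frac12)^{n+1/2}}.
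\end{equation}

\begin{theorem}\label{main}
Let $u_0$ satisfy Assumptions \ref{ass}, let $t$ be a regular time, and let $x_*<x'<x^+$. There is $\delta_0>0$ such that, as $\e\to0$,
\begin{equation}\label{expansion}
u(x,t,\e)=B(x)+2\sum_{n:\,x_n\ge x'}a_n^2\sech^2X_n+\bigO(\e),\qquad X_n=a_n\frac{x-x_n}{\e}-\frac{d_n}2,
\end{equation}
uniformly for $x$ in compact subsets of $(x',x^++\delta_0]$. If the catastrophe is generic and $t$ is close to $t_c$, the supremum of the absolute value of the remainder over $[x_0,x^+]$ is at least $c\e$ for small $\e$, with $c>0$.
\end{theorem}

\begin{corollary}\label{cor}
Under the same hypotheses, uniformly for $x<x^+$ in compact subsets of $(x_*,x^+]$,
\begin{equation}\label{elliptic}
u(x,t,\e)=\beta_2+\beta_3-\beta_1+2(\beta_1-\beta_3)\dn^2\left(\frac{2K\nu(x)}{\e}+K;s\right)+\bigO\left(\frac{\e}{\nu(x)}\right).
\end{equation}
\end{corollary}

\begin{remark}
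Since $\nu(x)$ is comparable to $(x^+-x)/|\ln(x^+-x)|$ near $x^+$, the elliptic wave is accurate as soon as $x^+-x\gg\e|\ln\e|$. It is not accurate closer to the edge. Indeed, at $x=x_n$ with $n$ fixed, it gives the pulse height $2(v^+-u^+)$, whereas (\ref{expansion}) gives $2(v^+-u^+)\sech^2(d_n/2)$, and $d_n<0$. The shift $d_n\sim-1/(24n)$ accounts for the discrepancy between the two approximations noted in \cite{CG3,GK}. In the interior of the zone, (\ref{elliptic}) has the error $\bigO(\e)$ expected in \cite{GK}. It holds for the given smooth data, whereas \cite{DVZ} replaces the reflection coefficient by its WKB approximation.
\end{remark}

\begin{remark}
Formula (\ref{CG}) follows on linearizing the phases at the edge, see the end of Section \ref{sec sum}. The term $\e\ln^2\e$ in (\ref{CG}) bounds the error of this linearization.
\end{remark}

\begin{remark}
The theorem does not include the leading edge or regions with several phases. It also excludes the times at which $\varphi$ has several zeros or a degenerate one, where different asymptotics are to be expected. The exclusion of $\xi=0$ in (R2), on the other hand, is a limitation of our proof. At the edge it removes at most one time. For later times, it can end the interval $(x_*,x^+]$ before the leading edge is reached.
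\end{remark}

\begin{remark}
Hermite parametrices at an emerging band come from \cite{BL,C,Mo,CG3}, following \cite{Ey}, and growing degrees were used in \cite{BLM,BM}. Prescribing an integer number of particles in a band is an idea from \cite{BDE}. We treat smooth data by the $\db$ method of McLaughlin and Miller \cite{MM}. The use of a Weyl function to continue the reflection coefficient analytically is related to \cite{Ry}.
\end{remark}

Section \ref{sec RH} contains the Riemann-Hilbert (RH) problem and the semiclassical estimates that we need. In Section \ref{sec analysis} we analyze this problem with a $G$-function for which $\nu/\e$ is an integer $N$, and with one parametrix of degree $N$ for the whole band. The results stated above are deduced in Section \ref{sec proofs}.

\section{RH problem for KdV and semiclassical estimates}\label{sec RH}

We write $\sigma_2,\sigma_3$ for the Pauli matrices and $\sigma_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, so that $i\sigma_2=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Positive constants $c,C$ do not depend on $x$ or $\e$.

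\subsection{RH problem for $M$}

Assumption \ref{ass}(a) is preserved by the KdV flow \cite{Kato}. By interpolation it implies $(1+|x|)\partial_x^ku\in L^1$ for all $k$. The Lax pair
\[
\e^2\psi_{xx}+u\psi=\lb\psi,\qquad \psi_t=u_x\psi-(4\lb+2u)\psi_x
\]
has Jost solutions $j_L\sim e^{\alpha/\e}$ as $x\to-\infty$ and $j_R\sim e^{-\alpha/\e}$ as $x\to+\infty$, where $\alpha=x\lb^{1/2}-4t\lb^{3/2}$. They are analytic for $\Im\lb>0$ and continuous up to $\mathbb R$; see \cite{DT} for this and for their large $\lb$ expansions. Since $u_0<0$, neither their Wronskian nor their values at $t=0$ vanish for $\Im\lb\ge0$. Let $\psi_L=(2\lb^{1/2})^{-1/2}j_L$, and let $\psi_R$ be the multiple of $j_R$ with $\e(\psi_R\psi_L'-\psi_L\psi_R')=1$. For $\lb<0$, the reflection coefficient $r(\lb)$ is defined by $\psi_R=-i\overline{\psi_L}+ir\psi_L$. Put
\begin{equation}\label{M}
M=\begin{pmatrix}\psi_R&i\psi_L\\ \e\psi_R'&i\e\psi_L'\end{pmatrix}\quad\mbox{for }\Im\lb>0,\qquad M(\lb)=\overline{M(\bar\lb)}\sigma_3\quad\mbox{for }\Im\lb<0.
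\end{equation}
The matrices $S$, $\Pinf$ and $P$ below are extended to the lower half plane by the same rule. Then $M$ has the following properties.
\begin{itemize}
\item[(a)] $M$ is analytic in $\mathbb C\setminus\mathbb R$, and $\det M=i$.
\item[(b)] $M_+=M_-$ on $(0,\infty)$, and $M_+=M_-J[r]$ on $(-\infty,0)$, where
\[
J[r]=\begin{pmatrix}r&1\\|r|^2-1&\bar r\end{pmatrix}=\begin{pmatrix}1&0\\ \bar r&1\end{pmatrix}i\sigma_2\begin{pmatrix}1&0\\ r&1\end{pmatrix}.
\]
\item[(c)] $Me^{\alpha\sigma_3/\e}=\lb^{-\sigma_3/4}\left(M_0+\bigO(\lb^{-1/2})\right)$ as $\lb\to\infty$, where $M_0=\frac1{\sqrt2}\left(\begin{smallmatrix}1&i\\-1&i\end{smallmatrix}\right)$.
\end{itemize}
We recover $u$ from the diagonal Green function:
\begin{equation}\label{recover}
M_{11}M_{12}=\frac{i}{2\lb^{1/2}}\left(1+\frac{u(x,t,\e)}{2\lb}+o(\lb^{-1})\right),\qquad\lb\to+i\infty.
\end{equation}

\subsection{Estimates for the Jost solutions}

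In this subsection $t=0$, and the space variable is $y$. Let $m_{L}=\e j_{L}'/j_{L}$ and $m_{R}=\e j_{R}'/j_{R}$, so that $\Im m_L\ge0\ge\Im m_R$ for $\Im\lb\ge0$. Write $p=\sqrt{\lb-u_0(y)}$ and
\[
\A(y,\lb)=y\lb^{1/2}+\int_{-\infty}^y(p-\lb^{1/2}),\qquad \tau_L(\lb)=\int_{f_L(\lb)}^0p\,dy,\qquad \tau_R(\lb)=\int_0^{f_R(\lb)}p\,dy.
\]
Define $\Delta(y,\lb)$ by $\psi_L=(2p)^{-1/2}e^{\A/\e+\Delta}$, with $\Delta\to0$ as $y\to-\infty$ for $\Im\lb>0$, and by continuity for real $\lb$.

\begin{lemma}\label{lem WKB}
Let $\delta>0$. The following estimates hold, as do their mirror images for $j_R$.
\begin{itemize}
\item[(i)] $\Delta=\bigO(\e)$ and $m_L=p+\bigO(\e)$, if $y=0$ and $\lb$ lies in a compact subset of $(-1,0)$, or if $y<0$ is fixed and $\lb$ lies in a compact subset of $(-\infty,u_0(y))$.
\item[(ii)] $r=\bigO(\e\lb^{-2})$ for $\lb\le-1-\delta$.
\item[(iii)] $|\Delta(0,\lb)|\le C\e(\Im\lb)^{-6}$ for $\Im\lb>0$ and $\delta\le|\lb|\le1/\delta$.
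\item[(iv)] Let $y_2<0$ and $u_0(y_2-1)<-2\delta$. For $-\delta\le\lb\le0$ we have $m_L(0,\lb)=p+\bigO(\e)$ and $\Im m_L(0,\lb)\le C\exp(-\frac2\e\int_{y_2}^0p\,dy)$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are the classical Liouville-Green and Airy approximations for smooth potentials \cite[Chapters 6, 10, 11]{Olver}. Their error-control integrals converge because the derivatives of $u_0$ are integrable. Across the turning point, $\psi_L$ is approximated with relative error $\bigO(\e)$ by a multiple of $\Ai(e^{-2\pi i/3}\,\cdot\,)$. This function has no real zeros, so the branch of $\Delta$ is the one stated in (i).

In (iii), $\Re p>0$ and $|p|^2\ge\Im\lb$. The Liouville-Green bound on the real $y$-axis therefore gives $|\Delta|\le C\e(\Im\lb)^{-5/2}$ whenever the right side is small. Gronwall's inequality gives $\Re\Delta\le C/\e$. Hence $|\Delta|\le C/(\e\,\Im\lb)$, by the Borel-Carath\'eodory inequality in a disk of fixed radius tangent to $\mathbb R$. In the remaining range $\Im\lb\le C\e^{2/5}$, this implies (iii).

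In (iv) we may assume $\lb=-\kappa^2<0$. Put $f=|j_L|^2$ and $\mathcal H=\e^2|j_L'|^2-p^2f$. Then $f\,\Im m_L=\kappa$, $\mathcal H'=u_0'f$ and $\mathcal H(-\infty)=2\kappa^2$. For $y\le0$ we thus have $\mathcal H\le2\kappa^2$, which is equivalent to $|m_L-i\kappa|^2\le-u_0$. So $|m_L|\le2$ and $f\ge\kappa/2$. On $[y_2-1,y_2]$ we have $\e^2f''\ge2\delta f$. If $f'(y_2)<0$, it follows that $f(y)\ge f(y_2)\cosh(c(y_2-y)/\e)$ on this interval. For small $\e$ this contradicts
\[
\int_{y_2-1}^{y_2}|u_0'|f\,dy\le2\kappa^2-\mathcal H(y_2)\le5f(y_2).
\]
Hence $\Re m_L(y_2)\ge0$. The growing Liouville-Green solution on $[y_2,0]$ therefore enters $j_L/j_L(y_2)$ with a coefficient bounded away from zero. This gives both assertions.
\end{proof}

For $\lb<0$ we have $2|\psi_L|^2\Im m_L=1$ and $ir\psi_L^2=(m_L-m_R)^{-1}-(m_L-\overline{m_L})^{-1}$. Part (i) then yields
\begin{equation}\label{Imm}
\Im m_L(0,\lb)=p\,e^{-2\tau_L/\e}(1+\bigO(\e)),\qquad \Im m_R(0,\lb)=-p\,e^{-2\tau_R/\e}(1+\bigO(\e))
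\end{equation}
on compact subsets of $(-1,0)$. For fixed $y_1<0$, it also yields
\begin{equation}\label{top}
r(\lb)=-i\,\frac{p+m_R}{p-m_R}(y_1,\lb)\,e^{-2\A(y_1,\lb)/\e}+\bigO(\e)
\end{equation}
on compact subsets of $(-\infty,u_0(y_1))$. The quotient in (\ref{top}) is analytic for $\Im\lb>0$. It is bounded near these sets, because $|p-m_R|\ge\Im p$. This is all that we need to know about the point $\lb=-1$.

\section{Asymptotic analysis of the RH problem}\label{sec analysis}

\subsection{$G$-function with prescribed mass}

Suppose that (\ref{mod}) holds, but not necessarily $\ell=0$. For $\Im\lb\ge0$ define
\begin{equation}\label{g}
g(\lb)=-i\pi\nu-\int_{\beta_3}^\lb w(z)\left\langle\frac{\Theta(\eta)}{z-\eta}\right\rangle dz.
\end{equation}
Since $\langle(\lb-\eta)^{-1}\rangle=(\lb-\beta_1)^{-1/2}(\lb-\beta_2)^{-1/2}$, we have
\begin{equation}\label{gprime}
g'+(\lb-\beta_3)^{1/2}\Theta=wh
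\end{equation}
at all real points where $\Theta$ is defined. It follows that
\begin{equation}\label{gprops}
\begin{aligned}
&\Re g=0\ \mbox{ on }(-\infty,\beta_3],&&\Im g=-\pi\nu\ \mbox{ on }[\beta_3,\beta_2],&&\Im g=0\ \mbox{ on }[\beta_1,\infty),\\
&\Re g<0\ \mbox{ on }(\beta_3,\infty),&&\Re g+W=\varphi\ \mbox{ on }(\beta_3,0).
\end{aligned}
\end{equation}
The expansion of $g$ at infinity contains only odd powers of $\lb^{1/2}$, and (\ref{mod}) says that
\begin{equation}\label{ginf}
g=(x-\xi)\lb^{1/2}-4t\lb^{3/2}+\bigO(\lb^{-1/2}).
\end{equation}
We also need the Abelian integral
\[
k(\lb)=\int_{\beta_3}^\lb\frac{z-\lb_0}{2w(z)}\,dz,\qquad \lb_0=\beta_3+(\beta_1-\beta_3)\frac{E'}{K'}\in[\beta_2,\beta_1].
\]
It is imaginary on $(-\infty,\beta_3)$, it is real on $(\beta_3,\beta_2)\cup(\beta_1,\infty)$, and $k=\lb^{1/2}+\bigO(\lb^{-1/2})$. By Legendre's relation, $\Re k=a$ on the band.

\begin{lemma}\label{lem family}
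Fix $t$. Near a regular solution, (\ref{mod}) and the value of $\nu\ge0$ determine $\xi,v,\rho^2$ as smooth functions of $(x,\nu)$, up to $\nu=0$. We have
\begin{equation}\label{dell}
\partial_x\ell=a,\qquad\partial_\nu\ell=\Lambda.
\end{equation}
The functions $a$, $B$, $\Lambda_0=\Lambda+\frac12\ln\nu$ and $\ell_0=\ell+\frac12(\nu\ln\nu-\nu)$ are smooth up to $\nu=0$. At $\nu=0$,
\begin{equation}\label{Lambda0}
a^2=v-\beta_3,\qquad B=\beta_3,\qquad e^{\Lambda_0}=4a^2\sqrt{2a\,h(v)}.
\end{equation}
\end{lemma}

\begin{proof}
The right sides of (\ref{mod}) and $\nu/\rho^2$ are smooth and even in $\rho$, hence smooth in $\rho^2$. At $\rho=0$ the map $(\rho^2,\xi,v)\mapsto(\nu,x,6t)$ can be brought to triangular form, with diagonal derivatives $\frac12\sqrt{v-\beta_3}\,h(v)$, $1+6tu_0'(\xi)$ and $h(v)$. These are positive by (R1) and (R2).

Let $\rho>0$, and let a dot denote a variation of $(\xi,\beta_1,\beta_2)$ with $\dot t=0$. Put $\Gamma=\dot g+(\lb-\beta_3)^{1/2}\dot\xi$. Because $\dot W=(\lb-\beta_3)^{1/2}\dot\xi$, the derivative $\Gamma'$ is the variation of $wh$ near the band. So $w\Gamma'$ is real on $\mathbb R$ and bounded near the $\beta_j$, and by (\ref{ginf}) it is a polynomial of degree at most one. Its coefficients are fixed by (\ref{ginf}) and by $\Im\int_{\beta_2}^{\beta_1}\Gamma'=\pi\dot\nu$. Since $\int_{\beta_2}^{\beta_1}|w|^{-1}=\pi/a$, we obtain
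\[
\Gamma'=\dot x\,k'-\dot\nu\,a/w.
\]
Now $\dot\ell=\Re\Gamma(\beta_2)=\int_{\beta_3}^{\beta_2}\Gamma'=a\dot x+\Lambda\dot\nu$, which is (\ref{dell}).

If $\dot x=\dot\nu=0$, then $\Gamma'=0$. The singular parts of $\Gamma'$ at $\beta_1$ and $\beta_2$ give $h(\beta_j)\dot\beta_j=0$ for $j=1,2$. The one at $\beta_3$ gives $(1+\kappa u_0'(\xi))\dot\xi=0$, where $\kappa=-\lim_{\lb\to\beta_3}g'/(\lb-\beta_3)^{1/2}>0$. The factor $1+\kappa u_0'(\xi)$ is clearly positive if $\xi>0$. If $\xi<0$, it is positive by (\ref{gprime}) and (R2), as $\Theta(\beta_3)=-1/u_0'(\xi)$. So the inverse function theorem applies in all cases.

Finally, $a^{-1}=\langle(\eta-\beta_3)^{-1/2}\rangle$ and $B=2v-\beta_3-2a\langle(\eta-\beta_3)^{1/2}\rangle$ are even in $\rho$. The number $e^{-\Lambda}$ is the nome of the parameter $m=1-s^2=2z/(1+z)$, where $z=\rho/(v-\beta_3)$. The change $z\to-z$ sends $m$ to $m/(m-1)$, and this changes the sign of the nome. Hence $e^{-\Lambda}=z/8+\dots$ is odd and analytic in $z$. The remaining assertions follow.
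\end{proof}

The inequalities (R1) and (R2) persist along the curve $\ell=0$ near a regular solution. Here we use that $W'\to\infty$ as $\lb\uparrow0$, and that $\Theta\to\infty$ as $\lb\downarrow-1$ if $\xi<0$, both locally uniformly in $\xi$. This gives the family of regular solutions in the introduction, with $\nu'(x)=-a/\Lambda$.

\subsection{Transformation $M\mapsto S$}

By compactness, it suffices to treat $x$ in a small neighborhood of one point $\hat x\in(x_*,x^+]$. We write $\hat\xi,\hat\beta_j$ for the values at $\hat x$. We assume $\hat\xi<0$; the changes for $\hat\xi>0$ are given at the end of Section \ref{sec Airy}. Let $N$ be an integer nearest to $\nu(x)/\e$. \emph{In the rest of Section \ref{sec analysis}, all quantities are evaluated at $(x,\nu)=(x,N\e)$.}

For $0<\delta'\ll\delta\ll1$, consider the rectangles of height $|\Im\lb|<\delta'$ over the following intervals:
\[
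U_0:\ (-1-2\delta,\hat\beta_3-\delta),\qquad U_A:\ (\hat\beta_3-\delta,\hat\beta_3+\delta),\qquad U_H:\ (\hat\beta_2-\delta,\hat\beta_1+\delta).
\]
The neighborhood of $\hat x$ is chosen after $\delta$ and $\delta'$. For a smooth real function $f$ on $\mathbb R$, let
\[
\tilde f(\lb)=\sum_{j=0}^{20}f^{(j)}(\Re\lb)\frac{(i\,\Im\lb)^j}{j!},\qquad\mbox{so that }\db\tilde f=\bigO(|\Im\lb|^{20}).
\]
Take a cutoff $\chi$ which is supported in $(\hat\beta_3+\delta,1)$ and equals $1$ near $[\hat\beta_2-\delta,0]$. We multiply $\tilde\chi$ by a cutoff in $\Im\lb$ which equals $1$ for $|\Im\lb|\le\delta$, and keep the name $\tilde\chi$. With $g_0=g+\int_0^\xi p\,dy$, define
\begin{equation}\label{S}
G=\A(0,\lb)+g_0,\qquad S=M\exp\left[\left(G/\e+\tilde\chi\,\Delta(0,\lb)\right)\sigma_3\right].
\end{equation}
On $(-1,0)$ put $\phi_L=\tau_L+g_0$ and $\phi_R=\tau_R-g_0$. By (\ref{gprime}) and (\ref{gprops}),
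\begin{equation}\label{phi}
\phi_L'=wh,\qquad\phi_L(\beta_3)=-i\pi N\e,\qquad\phi_L(\beta_1)=\ell,\qquad\Re\phi_R>0.
\end{equation}
In particular $\Re\phi_L=\varphi$ on $(\beta_3,0)$.

\subsubsection*{RH problem for $S$}
\begin{itemize}
\item[(a)] $S$ is continuous up to $\mathbb R$ from both sides. It is analytic off $\mathbb R$, except on the support of $\db\tilde\chi$, where $S^{-1}\db S=\bigO(\e)$.
\item[(b)] $S_+=S_-J_S$, where $J_S=I$ on $(0,\infty)$, $J_S=I+\bigO(e^{-c/\e})$ on $[-\delta,0]$, and $J_S=J[\hat r]$ on $(-\infty,\beta_3)$ with $\hat r=re^{2G/\e}$. On $[-1+\delta,-\delta]$,
\begin{equation}\label{JS}
J_S=\begin{pmatrix}e^{2i\Im\phi_L/\e}(1+e_1)&e^{-2\Re\phi_L/\e}(1+e_2)\\-e^{-2\Re\phi_R/\e}(1+e_3)&e^{-2i\Im\phi_L/\e}(1+e_4)\end{pmatrix},\qquad e_j=\bigO(\e).
\end{equation}
Where $\chi=1$, we have $e_1,e_4=\bigO(e^{-c/\e})$.
\item[(c)] $S=\lb^{-\sigma_3/4}(M_0+\bigO(\lb^{-1/2}))$ as $\lb\to\infty$.
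\end{itemize}

The estimate in (a) is Lemma \ref{lem WKB}(iii), and (c) follows from (\ref{ginf}). The jumps on $(0,\infty)$ and $(-\infty,\beta_3)$ follow from those of $M$, since $G$ is real on the first interval and imaginary on the second.

To find the other jumps, suppose first that $\tilde\chi=1$. Then $Se^{-g_0\sigma_3/\e}$ is the solution of the Lax pair which at $x=t=0$ equals
\[
\begin{pmatrix}n_R&in_L\\n_Rm_R&in_Lm_L\end{pmatrix},\qquad n_L=(2p)^{-1/2},\qquad n_Ln_R(m_L-m_R)=1,
\]
with all functions taken at $y=0$. This matrix is continuous at $\lb=0$. The Lax pair is real for real $\lb$, so the jump can be computed at $x=t=0$. It equals
\[
\begin{pmatrix}\bar n_Ln_R(\overline{m_L}-m_R)&2|n_L|^2\,\Im m_L\\2|n_R|^2\,\Im m_R&\bar n_Rn_L(m_L-\overline{m_R})\end{pmatrix}.
\]
Together with (\ref{Imm}), this gives (\ref{JS}). Where $\chi\ne1$, the additional factor $e^{(\chi-1)\Delta\sigma_3}$ is $I+\bigO(\e)$.

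Near $0$, the function $\varphi$ is positive and increasing. We can therefore fix $y_2<\xi$ such that $g+\int_{y_2}^\xi p\,dy>0$ at $\lb=0$, and hence on $[-\delta,0]$ for small $\delta$. We also have $-g+\int_\xi^{y}p\,dy>0$ there, for any fixed $y>\max(\xi,0)$. Lemma \ref{lem WKB}(iv) and its mirror image now give the estimate on $[-\delta,0]$.

\subsection{Outside parametrix}

Let $\omega_N=\ln\big(N!\,e^N/(\sqrt{2\pi N}\,N^N)\big)=\bigO(1/N)$, and define
\begin{equation}\label{X}
X=\frac\ell\e-\frac{\omega_N}2\quad(N\ge1),\qquad X=\frac\ell\e+\frac{\Lambda_0}2+\frac14\ln\frac{2\pi}\e\quad(N=0).
\end{equation}
Put $Y=X/a$ and $b=\sqrt{2N\e}$. For $N\ge1$, the numbers $b$, $\rho$ and $e^{-\Lambda}$ are comparable. We have $\ell=\int_{\nu(x)}^{N\e}\Lambda(x,\nu)\,d\nu$, and $\Lambda$ varies by $\bigO(1)$ on the range of integration. For $N=0$ we have $\ell\ge\ell(x_0,0)=\frac\e4\ln\e+\bigO(\e)$. Consequently
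\begin{equation}\label{Xbound}
|X|\le\frac\Lambda2+C\ \mbox{ and }\ e^{2|X|}\le\frac Cb\quad(N\ge1),\qquad X\ge-C\quad(N=0).
\end{equation}

\subsubsection*{RH problem for $\Pinf$}
\begin{itemize}
\item[(a)] $\Pinf$ is analytic off $(-\infty,\beta_3]\cup[\beta_2,\beta_1]$, and $\det\Pinf=i$.
\item[(b)] Its jump is $i\sigma_2$ on $(-\infty,\beta_3)$. If $N\ge1$, its jump on the band is $e^{-X\sigma_3}i\sigma_2e^{X\sigma_3}$. If $N=0$, the function $\Pinf\big(I-\frac{4ia^2e^{-2X}}{\lb-v}\sigma_+\big)$ is analytic at $v$.
\item[(c)] $\Pinf=\lb^{-\sigma_3/4}(M_0+\bigO(\lb^{-1/2}))$ as $\lb\to\infty$.
\end{itemize}

For $N\ge1$, let $\mu(Y)=\beta_1-(\beta_1-\beta_3)\dn^2(\sqrt{\beta_1-\beta_3}\,Y+K)$ and $q=\beta_1+\beta_2+\beta_3-2\mu$. By \cite[22.11.14]{DLMF}, the cnoidal wave $q$ is a lattice of solitons:
\begin{equation}\label{lattice}
q=B+2a^2\sum_{j\in\mathbb Z}\sech^2\left(X+(j+\tfrac12)\Lambda\right).
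\end{equation}
Let $\mathcal U(Y,\lb)$ be the fundamental matrix of $\psi_{YY}+q\psi=\lb\psi$ with $\mathcal U(0,\lb)=I$. It is entire in $\lb$ and real for real $\lb$. Hence
\[
\Pinf=\mathcal U(Y,\lb)\left(\frac{w}{\lb-\beta_2}\right)^{-\sigma_3/2}M_0\,e^{Yk\sigma_3}
\]
satisfies (a) and (b), with fourth-root singularities at the $\beta_j$. We have $\mu(0)=\beta_2$ and $\mu'^2=4w(\mu)^2$, so $\sqrt{\lb-\mu}\,\exp(\mp\int_0^Yw/(\lb-\mu))$ solve the differential equation. Therefore
\begin{equation}\label{Bloch}
\Pinf=\sqrt{\frac{\lb-\mu}{2w}}\begin{pmatrix}1&i\\ \dfrac{-\mu'/2-w}{\lb-\mu}&i\,\dfrac{-\mu'/2+w}{\lb-\mu}\end{pmatrix}\exp\left[\sigma_3\int_0^Y\left(k-\frac w{\lb-\mu}\right)\right],
\end{equation}
which proves (c).

For $N=0$ we have $k=(\lb-\beta_3)^{1/2}$. We take $q=\beta_3+2a^2\sech^2X$ and
\[
\Pinf=\begin{pmatrix}\psi_1&i\psi_2\\ \partial_Y\psi_1&i\partial_Y\psi_2\end{pmatrix}e^{Yk\sigma_3},\qquad\psi_{1,2}=\frac{e^{\mp kY}}{\sqrt{2k}}\,\frac{k\pm a\tanh aY}{k\pm a}.
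\]
The condition at $v$ holds because the residue of $\psi_2$ at $\lb=v$ is $4a^2\psi_1$. In both cases, as $\lb\to+i\infty$,
\begin{equation}\label{Pexp}
\Pinf_{11}\Pinf_{12}=\frac i{2\lb^{1/2}}\left(1+\frac q{2\lb}+\bigO(\lb^{-2})\right),\qquad\frac{\Pinf_{2j}}{\Pinf_{1j}}=(-1)^j\lb^{1/2}+\bigO(\lb^{-1/2}).
\end{equation}

\begin{lemma}\label{lem outer}
Outside $U_H$, we have $\|\Pinf\|\le C(|\lb-\beta_3|^{-1/4}+|\lb|^{1/4})$.
\end{lemma}

\begin{proof}
This is clear for $N=0$, so let $N\ge1$. Suppose first that $|\lb-\mu|\ge c$ along the range of integration in (\ref{Bloch}). Then $k$ and $w/(\lb-\mu)$ both equal $(\lb-\beta_3)^{1/2}+\bigO(\beta_1-\mu)$; note that $\beta_1-\mu\ge2\rho$. By (\ref{Xbound}), $Y$ exceeds half a period by at most a constant, and $\int_0^K\dn^2=E\le\pi/2$. So the exponent in (\ref{Bloch}) is bounded, and the estimate follows. This covers $|\lb|\ge2$.

For $|\lb|\le2$, the same argument applies with $Y$ replaced by a point $Y'$ such that $\mu\ge\beta_2-\delta'/4$ between $0$ and $Y'$. By (\ref{Xbound}) and the exponential decay of the pulses in (\ref{lattice}), we can choose $|Y-Y'|\le C$. The transfer matrix from $Y'$ to $Y$ and the factor $e^{(Y-Y')k\sigma_3}$ are bounded.
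\end{proof}

\subsection{Lens and local parametrix near $\beta_3$}\label{sec Airy}

By (R2), $wh$ is $(\lb-\beta_3)^{1/2}$ times a smooth positive function on $(-1,\hat\beta_3+\delta]$. There is thus a smooth $\zeta_A$ with $\zeta_A'>0$ such that $\phi_L=\frac23\zeta_A^{3/2}-i\pi N\e$ on this interval. For $\Im\zeta>0$ and $z=\e^{-2/3}\zeta$, let
\[
\Psi_A(\zeta)=\sqrt{2\pi}\,\e^{-\sigma_3/6}\begin{pmatrix}\Ai(z)&e^{i\pi/3}\Ai(e^{-2\pi i/3}z)\\ \Ai'(z)&e^{-i\pi/3}\Ai'(e^{-2\pi i/3}z)\end{pmatrix}e^{\frac23z^{3/2}\sigma_3},
\]
and $Q_A=M_0^{-1}\zeta^{\sigma_3/4}\Psi_A$. The asymptotics of the Airy function give $Q_A=I+\bigO(\e|\zeta|^{-3/2})$ for $\arg\zeta\le2\pi/3$. For $\arg\zeta\ge2\pi/3$, the same holds up to the right factor $\left(\begin{smallmatrix}1&0\\ \exp(4z^{3/2}/3)&1\end{smallmatrix}\right)$. In particular $Q_A-I=\bigO(\e(\Im\zeta)^{-3/2})$. In $U_A$ we define
\[
P=\Pinf Q_A(\tilde\zeta_A).
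\]
On the real line, $P$ has the jump
\begin{equation}\label{JP}
J_P=\begin{pmatrix}e^{2i\Im\phi_L/\e}&e^{-2\Re\phi_L/\e}\\0&e^{-2i\Im\phi_L/\e}\end{pmatrix}.
\end{equation}
The function $\Pinf M_0^{-1}(\lb-\beta_3)^{\sigma_3/4}$ is analytic in $U_A$, and it is bounded by Lemma \ref{lem outer}. Hence, on the real line,
\begin{equation}\label{Airybound}
\|P\|\le C\min(\e^{-1/6},|\lb-\beta_3|^{-1/4}).
\end{equation}
Cauchy's estimate for $Q_A'$ and the bound on $\db\tilde\zeta_A$ give $(\db P)P^{-1}=\bigO(\e)$.

In $U_0$ we open a lens, using two approximations of $\hat r$:
\[
r_1=-i\,\frac{p+m_R}{p-m_R}(y_1,\lb)\exp\left[\frac2\e\left(g-\int_\xi^{y_1}p\,dy\right)\right],\qquad r_2=\exp\left(\frac4{3\e}\tilde\zeta_A^{3/2}\right).
\]
For real $\lb$ near $-1$, the function $g-\int_\xi^{y_1}p\,dy$ is imaginary. Its derivative has imaginary part $\Im g'+\frac12\int_\xi^{y_1}(u_0-\lb)^{-1/2}dy$. Since $u_0+1=\bigO(y^2)$, this is positive at $\lb=-1$ if $y_1<0$ is close to $0$. We fix such a $y_1$ before choosing $\delta$.

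Then $|r_1|\le Ce^{-c\Im\lb/\e}$ for $|\Re\lb+1|\le2\delta$, and $r_1=\hat r+\bigO(\e)$ on the real line by (\ref{top}). For $\Re\lb\ge-1+\delta$, the function $r_2$ satisfies the same bound, and $r_2=\hat r+\bigO(\e)$ on the real line by the $11$-entry of (\ref{JS}). Let $\chi_1$ be supported in $(-1-2\delta,-1+2\delta)$ and equal to $1$ on $[-1-\delta,-1+\delta]$. Let $\chi_2=1-\chi_1$ to the right of $-1$, and $\chi_2=0$ to the left. In $U_0$ we define
\[
P=\Pinf\begin{pmatrix}1&0\\ r_0&1\end{pmatrix},\qquad r_0=\tilde\chi_1r_1+\tilde\chi_2r_2.
\]
Then $\db r_0=\bigO(\e)$. On the real line, $P$ has the jump $J[r_0]=J_S+\bigO(\e)$, where we use Lemma \ref{lem WKB}(ii) to the left of $-1-\delta$. On the side common to $U_0$ and $U_A$ we have $r_0=r_2$, so the two definitions of $P$ agree there up to a left factor $I+\bigO(\e)$. On the rest of the boundaries of $U_0$ and $U_A$, we have $P=(I+\bigO(\e))\Pinf$.

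\medskip

If $\hat\xi>0$, we exchange the roles of $L$ and $R$ in Section \ref{sec RH}. That is, we take
\[
\psi_R=(2\lb^{1/2})^{-1/2}j_R=(2p)^{-1/2}e^{-\A/\e-\Delta},\qquad\A=y\lb^{1/2}-\int_y^\infty(p-\lb^{1/2}),
\]
and we normalize $\psi_L$ by the Wronskian. The definition (\ref{S}) and the jumps on $[-1+\delta,\infty)$ keep their form. On $(\beta_3,0)$ we still have $\phi_L=g+W$ and $\Re\phi_R>0$. On $(-1,\beta_3]$ we now have $\Re\phi_R=0$ and $\Re\phi_L>0$.

To the left of $\hat\beta_3+\delta$, conjugation by $i\sigma_2$ brings the jumps of $S$ to the form treated above, with $\phi_R$ in place of $\phi_L$. It does not change the jump of $\Pinf$ there. We have $\phi_R=\int_\xi^{f_R(\lb)}p\,dy-g$, and the derivative of each of the two terms is $(\lb-\beta_3)^{1/2}$ times a smooth positive function. The construction of this subsection therefore applies, with the mirror image of (\ref{top}) and $0<y_1<\xi$. Nothing else in the proof changes.

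\subsection{Local parametrix near the band}

\subsubsection{Change of variable}

The next lemma is a version of the isochore Morse lemma \cite{CV}. We prove it by Moser's path method.

\begin{lemma}\label{lem zeta}
For small $\delta$, there is a real function $\zeta$ on $[\hat\beta_2-\delta,\hat\beta_1+\delta]$, with $\zeta'\ge c$ and with each derivative bounded uniformly, such that $\zeta(\beta_1)=b$, $\zeta(\beta_2)=-b$, and
\[
\phi_L(\lb)=\ell+\int_b^{\zeta(\lb)}(z-b)^{1/2}(z+b)^{1/2}dz.
\]
If $N=0$, then $\zeta'(v)^2=a\,h(v)$.
\end{lemma}

\begin{proof}
Use the variable $z=\lb-v$. Let $H=\sqrt{\lb-\beta_3}\,h>0$, and let $\bar H$ be its mean for the weight $\sqrt{\rho^2-z^2}$. Thus $\bar H=2\nu/\rho^2$ if $\rho>0$, and $\bar H=H(0)$ if $\rho=0$. Put
\[
f(z)=(z^2-\rho^2)^{-3/2}\int_\rho^z(H-\bar H)\,(\sigma^2-\rho^2)^{1/2}d\sigma.
\]
The lower limit may be replaced by $-\rho$, so $f$ is real and smooth. It solves $(z^2-\rho^2)f'+3zf=H-\bar H$, and it depends linearly on $H$.

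The derivatives of $f$ are bounded uniformly as $\rho\to0$. To see this, split $H$ into its Taylor polynomial of degree $m-1$ at $0$ and a remainder. The polynomial contributes a polynomial with bounded coefficients, since the operator sends $z^j$ to $(j+3)z^{j+1}-j\rho^2z^{j-1}$. The remainder contributes $\bigO((|z|+\rho)^{m-1-j})$ to $f^{(j)}$ for $j<m$. This follows by rescaling to $\rho=1$ when $|z|\le2\rho$, and directly from the integral when $|z|\ge2\rho$.

Let $H_\tau=(1-\tau)\bar H+\tau H$. The flow of $dz/d\tau=-(z^2-\rho^2)f/H_\tau$ fixes $\pm\rho$, so it exists for $0\le\tau\le1$ on a fixed neighborhood of $[-\rho,\rho]$. It preserves $\int_\rho^{z}H_\tau(\sigma^2-\rho^2)^{1/2}d\sigma$. We take $\zeta$ to be $\bar H^{1/2}$ times the inverse of the time-one map.
\end{proof}

\subsubsection{Model RH problem}

For $N\ge1$, let $\pi_j$ be the monic Hermite polynomials for the weight $e^{-2Nz^2}$, and let $\mathcal C\pi_j(z)=\frac1{2\pi i}\int_{\mathbb R}\pi_j(\sigma)e^{-2N\sigma^2}\frac{d\sigma}{\sigma-z}$. With $\phi_0(z)=2\int_1^z(\sigma^2-1)^{1/2}d\sigma$ and $c_N=-2\pi i\|\pi_{N-1}\|^{-2}$, put
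\[
\Psi_N(z)=\left((4e)^Ne^{-\omega_N}\right)^{\sigma_3/2}\begin{pmatrix}\pi_N&\mathcal C\pi_N\\ c_N\pi_{N-1}&c_N\mathcal C\pi_{N-1}\end{pmatrix}e^{(N\phi_0-Nz^2+\omega_N/2)\sigma_3}.
\]
Apart from the conjugation by $e^{\omega_N\sigma_3/2}$, this is the usual normalized RH solution for orthogonal polynomials. Its jump on $\mathbb R$ is
\[
\begin{pmatrix}e^{2iN\Im\phi_0}&e^{-\omega_N-2N\Re\phi_0}\\0&e^{-2iN\Im\phi_0}\end{pmatrix}.
\]
Its outside parametrix is $\N(z)=\left(\frac{z-1}{z+1}\right)^{\sigma_2/4}$, which has the jump $i\sigma_2$ on $(-1,1)$.

\begin{lemma}\label{lem Hermite}
Let $\mathsf d=\dist(z,[-1,1])$. Uniformly for $N\ge1$ and $z\notin\mathbb R$, we have $\Psi_N=\bigO(N^{1/6})$. The diagonal entries of $\N^{-1}\Psi_N-I$ are $\bigO(N^{-1}\mathsf d^{-2})$, and its off-diagonal entries are $\bigO(N^{-1}\mathsf d^{-3})$. Moreover
\[
\int_{\mathbb R}\left(|\Psi_{N,11}|^2+|\Psi_{N,21}|^2\right)e^{-2N\Re\phi_0}dz\le C.
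\]
\end{lemma}

\begin{proof}
We use the uniform Plancherel-Rotach asymptotics of \cite{DKMVZ}. They state that $\Psi_N$ is $I+\bigO(1/N)$ times the following: $\N$ away from $\pm1$, and the Airy parametrix in fixed disks around $\pm1$. Inside a lens around $(-1,1)$ there is in addition the right factor $\left(\begin{smallmatrix}1&0\\ \pm e^{2N\phi_0}&1\end{smallmatrix}\right)$. The conjugation by $e^{\omega_N\sigma_3/2}=I+\bigO(1/N)$ does not affect these statements. The Airy parametrix is $\bigO(N^{1/6})$, and it equals $\N(I+\bigO(N^{-1}|z\mp1|^{-3/2}))$. In the lens, $|e^{2N\phi_0}|\le\exp(-cN\mathsf d^{3/2})$. Since $\N=\bigO(\mathsf d^{-1/4})$, we get $\N^{-1}\Psi_N-I=\bigO(N^{-1}\mathsf d^{-2})$ for $\mathsf d\le1$.

For $|z|\ge3/2$, the function $\N^{-1}\Psi_N-I$ is $\bigO(1/N)$, and its additive jump is analytic and $\bigO(e^{-cNz^2})$. By Cauchy's formula, it equals $C_1/z+C_2/z^2+\bigO(N^{-1}z^{-3})$ with $C_1,C_2=\bigO(1/N)$, uniformly up to $\mathbb R$. The symmetry $\Psi_N(-z)=\sigma_3\Psi_N(z)\sigma_3$, shared by $\N$, shows that $C_2$ is diagonal. The explicit norms
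\[
(4e)^N\|\pi_N\|^2=\pi e^{\omega_N},\qquad\|\pi_{N-1}\|^2=4\|\pi_N\|^2
\]
show that $\Psi_N$ and $\N$ both equal $I-\sigma_2/(2z)+\bigO(z^{-2})$, so $C_1=0$. They also give the integral bound.
\end{proof}

The purpose of $\omega_N$ is to make $C_1$ vanish. Without it, the conjugation by $e^{X\sigma_3}$ below would produce an error $\bigO(1/N)$ instead of $\bigO(\e)$.

\subsubsection{Construction of the parametrix}

In $U_H$ we define $P=\Pinf Q(\tilde\zeta)$, where
\begin{align*}
&Q(\zeta)=e^{-X\sigma_3}\,(\N^{-1}\Psi_N)(\zeta/b)\,e^{X\sigma_3},&&N\ge1,\\
&Q(\zeta)=I+e^{-2\ell/\e}\left(\frac1{2\pi i}\int_{\mathbb R}\frac{e^{-\sigma^2/\e}\,d\sigma}{\sigma-\zeta}-\frac{i\sqrt\e}{2\sqrt\pi\,\zeta}\right)\sigma_+,&&N=0.
\end{align*}
By Lemma \ref{lem zeta} and (\ref{X}), the jump of $P$ is exactly (\ref{JP}). Since $b^2/N=2\e$, Lemma \ref{lem Hermite} and (\ref{Xbound}) give, for bounded $\zeta$,
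\begin{equation}\label{Q}
Q(\zeta)=I+\bigO\left(\e\dist(\zeta,[-b,b])^{-3}\right).
\end{equation}
For $N=0$, (\ref{Q}) follows by expanding the Cauchy integral. Here we use that, by (\ref{Lambda0}) and (\ref{X}),
\begin{equation}\label{residue}
\frac{\sqrt\e}{2\sqrt\pi}\,e^{-2\ell/\e}=4a^2\zeta'(v)\,e^{-2X}\le C.
\end{equation}

\begin{lemma}\label{lem band}
We have $P=(I+\bigO(\e))\Pinf$ on $\partial U_H$, and $(\db P)P^{-1}=\bigO(\e)$ in $U_H$. On $\mathbb R\cap U_H$, the matrix $P$ is bounded by a power of $1/\e$, and the function $\Upsilon=e^{-2\Re\phi_L/\e}(|P_{11}|^2+|P_{21}|^2)$ satisfies $\|\Upsilon\|_{L^1}\le C$ and $\|\Upsilon\|_{L^\infty}\le C\e^{-1/2}$.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{Q}) and Lemma \ref{lem outer}. Let $N\ge1$, and write $\N_X=e^{-X\sigma_3}\N e^{X\sigma_3}$. The off-diagonal entries of $\N(z)$ are $\bigO(1/\mathsf d)$. So (\ref{Xbound}) gives $\N_X((\lb-v)/\rho)=\bigO(\dist(\lb,[\beta_2,\beta_1])^{-1})$. The function $A_0=\Pinf\N_X((\lb-v)/\rho)^{-1}$ has no jump in $U_H$ and only removable singularities. It is bounded on $\partial U_H$, hence in $U_H$. Thus $\Pinf=\bigO(|\Im\lb|^{-1})$ in $U_H$, and this is also true for $N=0$. By (\ref{Q}) and Cauchy's estimate,
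\[
(\db P)P^{-1}=\Pinf\,Q'Q^{-1}\,(\Pinf)^{-1}\,\db\tilde\zeta=\bigO(\e\,|\Im\lb|^{20-9}).
\]

On the real line, $P=A\,e^{-X\sigma_3}\Psi_N(\zeta/b)e^{X\sigma_3}$, with
\[
A=A_0\,e^{-X\sigma_3}\theta^{-\sigma_2/4}e^{X\sigma_3},\qquad\theta=\frac{\zeta-b}{\lb-\beta_1}\cdot\frac{\lb-\beta_2}{\zeta+b}.
\]
By Lemma \ref{lem zeta}, $\theta\ge c$ and $\theta=1+\bigO(\rho)$. So $A$ is bounded, by (\ref{Xbound}). Since $e^{-2\ell/\e}\le Ce^{-2X}$, we obtain
\[
\Upsilon\le\frac Cb\left(|\Psi_{N,11}|^2+|\Psi_{N,21}|^2\right)e^{-2N\Re\phi_0}\Big|_{z=\zeta/b}.
\]
Lemma \ref{lem Hermite} gives $\|\Upsilon\|_{L^1}\le C$ and $\Upsilon\le CN^{1/3}/b\le C\e^{-1/2}$, as well as the polynomial bound on $P$.

For $N=0$, the pole of $Q$ cancels that of $\Pinf$, by (\ref{residue}). On the real line, $P$ is then a bounded matrix times $I+\bigO(\e^{-1/2})\sigma_+$. Hence $\Upsilon\le C\e^{-1/2}e^{-\zeta^2/\e}$.
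\end{proof}

\subsection{Final RH problem}

Let $P=\Pinf$ outside the three rectangles, and let $R=SP^{-1}$. Let $\Sigma$ be the union of $(-\infty,0]$ and the boundaries of the rectangles. This contour does not depend on $x$ or $\e$.

\subsubsection*{RH problem for $R$}
\begin{itemize}
\item[(a)] $\db R=R\,\Omega$ off $\Sigma$, where $\Omega=\bigO(\e)$ is supported in a fixed compact set.
\item[(b)] $R_+=R_-(I+V)$ on $\Sigma$, where $\|V\|_{L^1}=\bigO(\e)$ and $\|V\|_{L^\infty}=\bigO(\e^{1/2})$.
\item[(c)] $R$ is bounded, and its first row tends to $(1,0)$ at infinity.
\end{itemize}

Properties (a) and (c), and the bound $V=\bigO(\e)$ on the boundaries of the rectangles, follow from the preceding subsections. Note that the support of $\db\tilde\chi$ avoids the rectangles. On the real line we have $V=P_-(J_SJ_P^{-1}-I)P_-^{-1}$, where $J_P$ is the jump of $P$. There are four cases.
\begin{itemize}
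\item To the left of $U_A$, Lemmas \ref{lem WKB}(ii) and \ref{lem outer} and Section \ref{sec Airy} give $V=\bigO(\e|\lb|^{-3/2})$.
\item In $U_A$, (\ref{JS}) and (\ref{Airybound}) give $V=\bigO(\e\min(\e^{-1/3},|\lb-\beta_3|^{-1/2}))$.
\item In $U_H$ we have $\chi=1$, so $J_SJ_P^{-1}-I=\bigO(\e)e^{-2\Re\phi_L/\e}\sigma_+ +\bigO(e^{-c/\e})$. The matrix $P_-\sigma_+P_-^{-1}$ is quadratic in the first column of $P_-$. Hence $V=\bigO(\e\Upsilon+e^{-c/\e})$, and Lemma \ref{lem band} applies.
\item On the remaining intervals, $V=\bigO(\e)$. Indeed, on their part in $(-1,-\delta]$ we have $\Re\phi_L\ge c$ by (R1), $\Re\phi_R\ge c$, and $e^{2i\Im\phi_L/\e}=1$ because $N$ is an integer.
\end{itemize}

A Neumann series for the solid Cauchy transform gives a continuous solution $D=I+\bigO(\e)$ of $\db D=D\Omega$, with $D=I+\bigO(\e)\lb^{-1}+\bigO(\lb^{-2})$ at infinity. Then $RD^{-1}$ is analytic off $\Sigma$, with jump $I+\widetilde V$, where $\widetilde V=DVD^{-1}$. Its first row $\mathbf r$ equals $(1,0)$ plus the Cauchy integral of $\mathbf r_-\widetilde V$. The $L^2$-boundedness of the Cauchy operator gives $\|\mathbf r_--(1,0)\|_{L^2}\le C\|V\|_{L^2}$. Therefore $\|\mathbf r_-\widetilde V\|_{L^1}\le C(\|V\|_{L^1}+\|V\|_{L^2}^2)=\bigO(\e)$. As $\lb\to+i\infty$, we conclude that
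\begin{equation}\label{Rexp}
R_{11}=1+\frac{R_1}\lb+o(\lb^{-1}),\qquad R_{12}=\frac{R_2}\lb+o(\lb^{-1}),\qquad R_1,R_2=\bigO(\e).
\end{equation}
We insert $S=R\Pinf$ in (\ref{recover}), noting that $S_{11}S_{12}=M_{11}M_{12}$. By (\ref{Pexp}),
\begin{equation}\label{cell}
u(x,t,\e)=q+4R_1-2R_2^2=q+\bigO(\e).
\end{equation}

\section{Proofs of the results}\label{sec proofs}

\subsection{Regularity of the trailing edge}\label{sec reg}

We prove Proposition \ref{prop reg}. For $\rho=0$ and $\Theta(v)=6t$, we have $\varphi=W-4t(\lb-\beta_3)^{3/2}$. We take this as the definition of $\varphi(\lb;\xi,t)$ for all $\xi$ and $t$. Then
\begin{equation}\label{phiF}
\varphi\ge\int_{\beta_3}^\lb(F(\eta)-6t)\sqrt{\lb-\eta}\,d\eta,\qquad\mbox{with equality if }\xi\le0.
\end{equation}
So $\varphi$ takes negative values if $\xi<0$ and $F(\beta_3)<6t$. For large $\xi$ it is positive, since $W\ge c$ and $\beta_3\to0$. Thus $\xi^+$ is finite for $t>t_c$, and $\varphi\ge0$ at $\xi=\xi^+$.

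By Sard's theorem we may assume that $6t$ is a regular value of $F$. If $\xi^+<0$, then $F\ge6t$ on $(-1,u^+]$. Equality is impossible at an interior point. At $u^+$ it would force $F'(u^+)<0$, contradicting $\varphi\ge0$. Hence $F>6t$, and so $\Theta>6t$, on $(-1,u^+]$.

In all cases, $\varphi>0$ for small $\lb-\beta_3>0$, uniformly for $\xi$ near $\xi^+$. For $\xi^+=0$ this follows from (\ref{phiF}), as $F\to\infty$ at $-1$. For $\xi^+>0$ it follows from $W(\beta_3)>0$. Also, $\varphi$ increases near $\lb=0$. By the definition of $\xi^+$, the function $\varphi(\cdot\,;\xi^+,t)$ therefore has a zero $v^+\in(u^+,0)$, at which $\varphi'=0$. The triple $(\xi^+,v^+,v^+)$ solves the modulation equations. It is regular unless $\xi^+=0$, or $\varphi''(v^+)=0$, or there is a second zero.

Since $\partial_t\varphi<0$, the function $\xi^+(t)$ is strictly increasing on the times considered, so it vanishes at most once. Next consider the solutions $(\xi,t,v)$ of $\varphi(v)=\varphi'(v)=0$ with $1+6tu_0'(\xi)>0$. We have
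\[
\partial_\xi\varphi=(1+6tu_0'(\xi))(\lb-\beta_3)^{1/2},\qquad\partial_t\varphi=-4(\lb-\beta_3)^{3/2},
\]
and the Wronskian of these functions of $\lb$ does not vanish. The solutions thus form countably many smooth arcs parametrized by $v$. On them, $\varphi''(v)=0$ implies $dt/dv=0$. By Sard's theorem, this happens only for a null set of times. The remaining parts are countably many graphs over $t$, with $d\xi/dt=4(v-\beta_3)/(1+6tu_0'(\xi))$. Two such graphs with different $v$ cross transversally in the $(t,\xi)$-plane. So a second zero occurs only at countably many further times. This proves the first assertion.

Now let the catastrophe be generic, and let $t-t_c$ be small. Then $6t$ is a regular value of $F$. For $\xi\ge0$, we have $W\ge\int_{-1}^\lb F(\eta)\sqrt{\lb-\eta}\,d\eta\ge(4t_c+c)(\lb+1)^{3/2}$. Hence $\xi^+<0$.

Consider any solution of the modulation equations with $\xi<0$. The equation $\langle\Theta\rangle=6t$ says that $6t$ is the mean of $F$ for a probability measure on $[\beta_3,\beta_1]$. This measure gives mass at most $\frac12+C\sqrt{|I|/(\beta_1-\beta_3)}$ to any interval $I$. As $t\downarrow t_c$, it must concentrate at $u_c$. So all $\beta_j$ tend to $u_c$, uniformly over such solutions.

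Fix a neighborhood $I_0$ of $u_c$ on which $F''>0$. On $I_0$, the function $\Theta$ is strictly convex, so $h'>0$. Since $\ell=0$, the function $h$ changes sign in $(\beta_3,\beta_2)$. Outside $I_0$ we have $\Theta(\lb)\ge6t_c+c$, while $\Theta$ is close to $6t_c$ on the band. So there $h$ has the sign of $\lb-u_c$. Thus $h$ has a single zero, and (R1) and (R2) follow. Every such solution is therefore regular, and in particular $t$ is a regular time.

By (\ref{mod}), $x_*$ is finite. If $\beta_2-\beta_3$ stayed away from $0$ along a sequence $x\downarrow x_*$, a limit point would be a regular solution with $\nu>0$. Lemma \ref{lem family} would then continue the family past $x_*$, a contradiction.\qed

\subsection{Summation of the solitons}\label{sec sum}

We prove (\ref{expansion}). Let $\nu_n=(n+\frac12)\e$. For $n\ge0$ with $|n-N|\le\e^{-1/2}$, define
\begin{equation}\label{Zn}
Z_n=\frac{\ell(x,\nu_n)}\e-\frac{d_n}2=\frac{\ell_0(x,\nu_n)}\e-\frac12\ln\frac{n!\,\e^{n+1/2}}{\sqrt{2\pi}}.
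\end{equation}
As $\ell_0$ is smooth and $\partial_\nu\ell_0=\Lambda_0$, we get from (\ref{X}) that
\begin{equation}\label{increments}
Z_n-Z_{n-1}=\Lambda(x,n\e)+\bigO(\e),\qquad Z_N=\begin{cases}X+\Lambda/2+\bigO(\e),&N\ge1,\\X+\bigO(\e),&N=0.\end{cases}
\end{equation}
Here and below, $a$, $B$ and $\Lambda$ without arguments are taken at $(x,N\e)$. All values of $\Lambda$ are bounded below by a positive constant.

Let $N\ge1$. We compare $Z_{N+j}$ with the argument $X+(j+\frac12)\Lambda$ in (\ref{lattice}). For $j=0$ and $j=-1$, their difference is $\bigO(\e)$. For the other $j\ge-N$ it is $\bigO(|j|^3/N)$, since $\e\le C/N$ and
\[
|\Lambda(x,(N+i)\e)-\Lambda|\le C|i|\e+\tfrac12\left|\ln(1+i/N)\right|\le Ci^2/N,\qquad N+i\ge1.
\]
For these $j$, by (\ref{Xbound}) and (\ref{increments}), both numbers lie in the same one of the two half-lines $\pm z\ge\Lambda+c|j|-C$. There, $\sech^2z$ and its derivative are $\bigO(N\e\,e^{-c|j|})$, because $e^{-2\Lambda}\le CN\e$. The total difference is thus $\bigO(\e)$. The terms of (\ref{lattice}) with $j<-N$ add up to $\bigO(N\e\,e^{-cN})=\bigO(\e)$. Those with $|j|>\e^{-1/2}$ are negligible.

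For $N=0$, we have $Z_n\ge\frac12|\ln\e|+cn-C$ for $n\ge1$, so these terms contribute $\bigO(\e)$. In both cases, (\ref{cell}) becomes
\begin{equation}\label{sumZ}
u(x,t,\e)=B+2a^2\sum_n\sech^2Z_n+\bigO(\e).
\end{equation}

Since $\ell(x_n,\nu_n)=0$, (\ref{dell}) gives $\ell(x,\nu_n)=\int_{x_n}^xa(y,\nu_n)\,dy$. Hence $|Z_n-X_n|\le C\e(1+X_n^2)$, and every point between $Z_n$ and $X_n$ has modulus at least $c|X_n|-C$. The function $\nu(x)$ is Lipschitz, so $|a-a_n|\le C\e(1+|X_n|)$ and $|X_n|\ge c|n-N|-C$. Replacing $a,Z_n$ by $a_n,X_n$ in (\ref{sumZ}) therefore costs at most $C\e\sum_n(1+X_n^2)e^{-c|X_n|}=\bigO(\e)$. The terms of (\ref{expansion}) with $|n-N|>\e^{-1/2}$ are negligible. Finally, $B=B(x)+\bigO(\e)$, because $|N\e-\nu(x)|\le\e/2$. This proves (\ref{expansion}).

\medskip

For Corollary \ref{cor}, we may assume $N\ge1$, since otherwise the error term is at least of order one. Replacing $N\e$ by $\nu(x)$ changes $a$, $B$ and $\Lambda$ by $\bigO(1/N)$. Moreover $X=(N-\nu(x)/\e)\Lambda(x,\nu(x))+\bigO(1/N)$. The series (\ref{lattice}) is uniformly Lipschitz in $a,B,X,\Lambda$ on the range (\ref{Xbound}). So (\ref{elliptic}) follows from (\ref{cell}) and the evenness and periodicity of $\dn$.

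To recover (\ref{CG}), expand $\ell_0$ in (\ref{Zn}) at $(x^+,0)$. By (\ref{Lambda0}), this gives $Z_n=\widehat X_n+\bigO((x-x^+)^2/\e+(n+1)^2\e)$, with the constant $\gamma^+=4(v^+-u^+)^{5/4}\sqrt{\Theta'(v^+)}$ of \cite{CG3}.

\subsection{Sharpness of the error term}

Let the catastrophe be generic, and let $t$ be close to $t_c$. For $x_0\le x\le x^+$ we can take $N=0$. Then $g=-4t(\lb-\beta_3)^{3/2}$ and $\partial_xG=(\lb-\beta_3)^{1/2}$. So $G=\alpha+G_1\lb^{-1/2}+\dots$, with $\partial_xG_1=-\frac12B(x,0)$. We also have $j_Le^{-\alpha/\e}=1-\frac1{2\e}\lb^{-1/2}\int_{-\infty}^xu+\bigO(\lb^{-1})$. Comparing the terms of relative order $\lb^{-1/2}$ in $S_{12}=(R\Pinf)_{12}$ and using (\ref{Rexp}), we find
\[
\int_{-\infty}^xu\,dx+2G_1=2\e a(\tanh X-1)+\bigO(\e^2)=2\e a_0(\tanh X_0-1)+\bigO(\e^2).
\]
The terms of (\ref{expansion}) with $n\ge1$ have total integral $\bigO(\e^2)$ over $[x_0,x^+]$. Hence the remainder $\mathcal E$ in (\ref{expansion}) satisfies
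\[
\int_{x_0}^{x^+}\mathcal E\,dx=\int_{x_0}^{x^+}\big(B(x,0)-B(x,\nu(x))\big)\,dx+\bigO(\e^2).
\]
Since $\nu'(x)=-a/\Lambda$, the length $x^+-x_0$ is comparable to $\e|\ln\e|$, and $\int_{x_0}^{x^+}\nu(x)\,dx$ is comparable to $\e^2|\ln\e|$. Thus $\sup|\mathcal E|\ge c\e$, provided that $\partial_\nu B(x^+,0)\ne0$.

To check this, we use the expansions
\[
B=\beta_3+\frac{\rho^2}{2(v-\beta_3)}+\bigO(\rho^4),\qquad x=f_L(\beta_3)+6t\beta_3-\rho^2\Theta'(v)+\bigO(\rho^4).
\]
At the edge, and for fixed $x$, they give
\begin{equation}\label{dB}
\frac{\partial B}{\partial(\rho^2)}=\frac1{2(v^+-u^+)}-\frac{\Theta'(v^+)}{\Theta(u^+)-6t}.
\end{equation}
As $t\downarrow t_c$, we know from Section \ref{sec reg} that $\Theta-6t=(\kappa+o(1))(\lb-v^+)(\lb-\lb_1)$ on $[u^+,v^+]$, where $\kappa>0$ and $\lb_1$ is the zero of $h$. The equation $\ell=0$ reads $\int_{u^+}^{v^+}(\Theta-6t)\sqrt{\lb-u^+}\,d\lb=0$. It gives $\lb_1-u^+=(\frac37+o(1))(v^+-u^+)$. Hence (\ref{dB}) equals $(\frac12-\frac43+o(1))/(v^+-u^+)$, which is not zero. This completes the proof of Theorem \ref{main}.\qed

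\end{document}
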